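\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Om}{\Omega}
\newcommand{\de}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\ti}{\widetilde}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Nonlocal obstacle problems]{Nonlocal obstacle problems: Regularity up to the fixed boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the obstacle problem $\min\{Lu-f,u\}=0$ in a smooth open set $\Om\subset\R^N$, with $u=0$ outside $\Om$, near points where the free boundary reaches $\de\Om$. Here $L$ is the fractional Laplacian $(-\Delta)^s$, $s\in(0,1)$, or any symmetric stable operator with a smooth positive kernel. We prove that $u/\delta^s$ is Lipschitz up to the boundary, where $\delta$ is the distance to $\de\Om$, and that this is optimal. At a contact point $z$, either $u$ vanishes to an order larger than $1+s$, or the free boundary is a $C^1$ graph which meets $\de\Om$ tangentially. In the second case, its height above $\xi\in\de\Om$ is either $O(|\xi-z|^2)$ or follows an exact logarithmic law. For $(-\Delta)^s$ the leading term in this law is $\frac{\pi}{s}(e\cdot(\xi-z))_+/|\log|\xi-z||$. The logarithmic law occurs in every domain. The proofs combine a Liouville theorem on the half-space, blow up arguments at two different scales and the Green representation of $u$.
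\end{abstract}

\maketitle

\section{Introduction}
Let $N\geq2$, $s\in(0,1)$ and let $\Om\subset\R^N$ be a bounded open set of class $C^\infty$. Suppose that a particle moves according to a symmetric stable process, that it may be stopped at any time, and that it must be stopped when it leaves $\Om$. The search for the best stopping rule leads to an obstacle problem in $\Om$ for the operator
\begin{equation}\label{eq:L}
Lw(x)=p.v.\int_{\R^N}(w(x)-w(y))K(x-y)\,dy .
\end{equation}
We assume throughout that $K\in C^\infty(\R^N\setminus\{0\})$ is positive, even and homogeneous of degree $-N-2s$. The model case is $L=(-\Delta)^s$. After subtracting the obstacle, the problem reads, in local form,
\begin{equation}\label{eq:OP}
\begin{cases}
\min\{Lu-f,\,u\}=0&\qquad\text{in }\Om\cap B_2,\\
u=0&\qquad\text{in }B_2\setminus\Om .
\end{cases}
\end{equation}
We take $f\in C^2(\ov{B_2})$, and by a solution we mean a viscosity solution $u\in L^\infty(\R^N)\cap C(B_2)$. The free boundary $\cF$ is the closure of $\Om\cap B_2\cap\de\{u>0\}$. The points of $\cF\cap\de\Om$ are called \emph{contact points}. We let $\delta\in C^\infty(\ov\Om)$ satisfy $0<\delta\leq\dist(\cdot,\de\Om)$ in $\Om$, with equality near $\de\Om$, and we extend $\delta$ by zero outside $\Om$.

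Inside $\Om$, solutions are of class $C^{1+s}$ and the free boundary is smooth near regular points when the data are smooth. For $(-\Delta)^s$ the theory goes back to Silvestre \cite{Sil} and Caffarelli, Salsa and Silvestre \cite{CSS}. For general kernels we refer to \cite{CRS,AR,FRS}, and to Ros-Oton, Torres-Latorre and Weidner \cite{RTW} for local estimates. For the Laplacian, the behaviour near $\de\Om$ is also classical. Solutions are $C^{1,1}$ up to the boundary \cite{Jen}, and the free boundary is a $C^1$ graph which touches $\de\Om$ tangentially. This is due to Apushkinskaya, Uraltseva and Shahgholian \cite{AU,Ura,SU}.

Much less is available at the contact points of \eqref{eq:OP}. H\"older continuity up to the boundary holds for a large class of kernels \cite{KKP}. The Lewy--Stampacchia inequality \cite{SV,MNS} shows that $Lu$ is bounded, and then the linear theory \cite{RS-stable} gives $u/\delta^s\in C^{s-\e}$. The finer global estimates of Borthagaray, Nochetto and Salgado \cite{BNS} are proved under an assumption which excludes contact points. The work closest to ours is that of Matevosyan and Petrosyan \cite{MP} on the Signorini problem, which corresponds to $L=(-\Delta)^{1/2}$ and a flat boundary. Using Almgren's frequency formula, they prove $C^{1/2}$ regularity and show that blow ups at contact points have homogeneity at least $3/2$. To our knowledge, the optimal regularity of $u/\delta^s$ and the tangential touch have remained open for every $s\in(0,1)$. We settle both questions here.

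\subsection{Boundary regularity of the solution}
\begin{theorem}\label{th:1}
Let $u$ be a solution to \eqref{eq:OP}. There exists $C>0$, depending only on $L$ and $\Om$, such that
$$
\|u/\delta^s\|_{C^{0,1}(\ov\Om\cap B_1)}\leq C\left(\|u\|_{L^\infty(\R^N)}+\|f\|_{C^2(B_2)}\right).
$$
\end{theorem}

\subsection{Boundary regularity of the free boundary}
We denote by $n(\xi)$ the unit interior normal at $\xi\in\de\Om$.

\begin{theorem}\label{th:2}
There exists $\alpha>0$, depending only on $L$ and $\Om$, with the following property. Let $u$ be a solution to \eqref{eq:OP} and let $z\in B_1$ be a contact point. Then, as $x\to z$, either
\begin{itemize}
\item[(i)] $u(x)=O(|x-z|^{1+s+\alpha})$, or
\item[(ii)] $u(x)=a_z\delta^{1+s}(x)+o(|x-z|^{1+s})$ for some $a_z>0$.
\end{itemize}
The points of type {\rm(ii)}, which we call \emph{regular}, form a relatively open subset of $\cF\cap\de\Om$. In a neighbourhood of such a point,
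\begin{equation}\label{eq:graph}
\{u>0\}=\{\xi+t\,n(\xi)\,:\,\xi\in\de\Om,\ t>\gamma(\xi)\}
\end{equation}
for a function $\gamma\geq0$ of class $C^1$. In particular $\cF$ meets $\de\Om$ tangentially there.
\end{theorem}

The restriction to regular points cannot be removed. Indeed, if $0\leq\psi\in C^\infty(\R^N)$, then $L(\psi\delta^s)\in C^\infty(\ov\Om)$ by \cite{Gru} or \cite[Corollary 2.3]{AR}. So $u=\psi\delta^s$ solves \eqref{eq:OP} with a smooth $f$, and $\{\psi=0\}$ can be any closed set.

We next give the rate at which $\cF$ leaves $\de\Om$. Let $\cA(\xi)=\int(1-\cos(\xi\cdot y))K(y)\,dy$ be the symbol of $L$. For a unit vector $n$, let $G_n$ be the Green function of $L$ in $\{x\cdot n>0\}$, and let $\cG_n(x,y)$ be the continuous extension of $G_n(x,y)(x\cdot n)^{-s}(y\cdot n)^{-s}$ up to the boundary. For a unit vector $e\perp n$ we put
\begin{equation}\label{eq:Lambda}
\Lambda(n,e):=\Gamma(1+s)^2\cA(n)\int_{S^{N-1}\cap n^\perp}\cG_n(0,\omega)\,(e\cdot\omega)_+\,d\mathcal H^{N-2}(\omega)>0 .
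\end{equation}

\begin{theorem}\label{th:3}
Let $z$ be a regular contact point. Then, as $\xi\to z$ on $\de\Om$, either $\gamma(\xi)=O(|\xi-z|^2)$, or there exists a unit vector $e\perp n(z)$ such that
\begin{equation}\label{eq:loglaw}
\gamma(\xi)=\frac{(e\cdot(\xi-z))_++o(|\xi-z|)}{\Lambda(n(z),e)\,\big|\log|\xi-z|\big|}.
\end{equation}
If $L=(-\Delta)^s$, then $\Lambda\equiv s/\pi$ in every dimension.
\end{theorem}

\begin{theorem}\label{th:4}
For every $L$ and $\Om$ there exists $f\in C^\infty(\R^N)$ such that the solution to $\min\{Lu-f,u\}=0$ in $\Om$, $u=0$ in $\R^N\setminus\Om$, has a regular contact point at which \eqref{eq:loglaw} holds.
\end{theorem}

Hence the first two theorems are optimal. At a regular contact point $u/\delta^s$ has normal derivative $a_z>0$, while its gradient vanishes on $\cF\cap\Om$. So $u/\delta^s\notin C^1(\ov\Om)$. Moreover, when \eqref{eq:loglaw} holds, $\nabla\gamma$ is not Dini continuous.

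Let us describe the proofs. We first classify the solutions on a half-space which grow at most like $|x|^{1+s}$, without using convexity or a monotonicity formula. Blow up and compactness, in the manner of \cite{RS-duke,FRS}, then show that $u/\delta^s$ is close to $a(r)\delta(x)+b(r)\cdot(x-z)$ in $B_r(z)$, with $b(r)$ tangential and small. This does not yet bound $a(r)$, which could change by a small factor at each of infinitely many scales. We therefore follow $a(r)$ and $b(r)$ through the Green representation of $u$. The coincidence set lies in a layer of thickness about $r|b|/a$, and a second blow up at that scale identifies $Lu-f$ in the layer. We obtain a discrete form of the equation $db/d|\log r|=-c|b|b/a$, with $c>0$. It makes the errors summable, and it also produces the logarithm in \eqref{eq:loglaw}.

The idea of following an approximating profile through the scales appears, for local equations, in \cite{ASW,ALS}. The dichotomy at the first nondegenerate scale is taken from Figalli, Ros-Oton and Serra \cite{FRS}. Free boundaries which are $C^1$ but not $C^{1,\mathrm{Dini}}$ were found in the two-phase membrane problem in \cite{SUW}.

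Section \ref{s:not} fixes the notations and recalls the results we use. A priori estimates are in Section \ref{s:apriori} and the Liouville theorem is in Section \ref{s:liouville}. Section \ref{s:reg} contains the iteration. The four theorems are proved in Section \ref{s:proofs}, and three technical lemmas are postponed to Section \ref{s:app}.

\section{Notations and preliminary results}\label{s:not}
We write $H=\{x_N>0\}$. The assumptions on $K$ are invariant under rotations, so we may rotate the coordinates freely. Until Section \ref{s:proofs}, constants depend only on $L$ and $\Om$ unless the context indicates otherwise.

We fix $\bar r\in(0,1/100)$ so small that the following holds. The map $(\xi,t)\mapsto\xi+tn(\xi)$ is a diffeomorphism for $|t|\leq10\bar r$, and $\delta(\xi+tn(\xi))=t_+$ there. Each set $\de\Om\cap B_{10\bar r}(z)$, $z\in\de\Om$, is a graph of slope at most $1/100$ over the tangent plane at $z$.

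We say that $D$ is \emph{admissible} if $D=(\Om-z)/r$ with $z\in\de\Om$ and $r\leq\bar r$, or if $D$ is a half-space with $0\in\de D$. We put $\delta_D=\delta(z+r\,\cdot)/r$ in the first case and $\delta_D=\dist(\cdot,\R^N\setminus D)$ in the second. Finally,
$$
\|w\|_{L^1_s}=\int_{\R^N}\frac{|w(x)|}{(1+|x|)^{N+2s}}\,dx,\qquad \|w\|_*=\|w\|_{L^\infty(B_1)}+\|w\|_{L^1_s}.
$$
We recall that $L(1-|x|^2)_+^s$ is a positive constant in $B_1$ and that $L(x_N)_+^s=0$ in $H$. The last identity holds along each line, and so it remains true for even homogeneous kernels which change sign. For these facts, the comparison principle and the linear interior estimates, see \cite{FR}.

\begin{lemma}\label{lem:known}
Let $D$ be admissible and $w\in C(\ov{B_1})$, with $\|w\|_*<\infty$.
\begin{itemize}
\item[(i)] If $\min\{Lw-g,w\}=0$ in $B_1$, then $\|w\|_{C^{1+s}(B_{1/2})}\leq C(\|w\|_*+\|g\|_{C^2(B_1)})$.
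\item[(ii)] If $Lw=g$ in $D\cap B_1$ and $w=0$ in $B_1\setminus D$, then
$$
\|w/\delta_D^s\|_{C^{s/2}(\ov D\cap B_{1/2})}\leq C(\|w\|_*+\|g\|_{L^\infty}),\qquad
\|w/\delta_D^s\|_{C^{2}(\ov D\cap B_{1/2})}\leq C(\|w\|_*+\|g\|_{C^2}).
$$
\item[(iii)] If $w\geq0$ in $\R^N$, $w=0$ in $B_1\setminus D$ and $Lw\leq0$ in $\{w>0\}\cap B_1$, then $w\leq C\|w\|_{L^1_s}\delta_D^s$ in $B_{1/4}$.
\item[(iv)] If $w\geq0$ in $\R^N$, $Lw\geq0$ in $B_1$ and $Q\subset B_R\setminus\ov{B_1}$ is compact, then $w(x)\geq c(R)\,(1-|x|^2)_+^s\int_Qw$, with $c(R)>0$.
\end{itemize}
\end{lemma}
\begin{proof}
Since $K$ is smooth, the far part of $w$ can be moved to the right hand side. Then (i) is \cite[Corollary 1.3]{RTW}, applied with an obstacle $\varphi$ such that $L\varphi=-g$ in $B_{3/4}$. For (ii), see \cite{RS-stable,FR} and \cite[Theorem 1.4]{AR}. In (iii), $w$ is a subsolution in all of $B_1$, so $w\leq C\|w\|_{L^1_s}$ in $B_{1/2}$ by \cite[Theorem 2.1]{RS-BH}. We then compare $w$ with its $L$-harmonic replacement in $D$ near the origin and use (ii). For (iv), we have $L(w-w1_Q)\geq c\int_Qw$ in $B_1$, and the comparison principle applies.
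\end{proof}

Since $1+s>2s$, it follows from (i) that $Lu$ is continuous in $\Om\cap B_2$ and that \eqref{eq:OP} holds pointwise. We will often use the following standard form of the maximum principle.

\begin{lemma}\label{lem:touch}
Let $w\in L^\infty(\R^N)\cap C(B_1)$ satisfy $Lw\leq-\lambda<0$ in $\{w>0\}\cap B_1$. If $\sup_{\R^N}w\leq c\lambda$, where $c=c(L)>0$, then $w\leq0$ in $B_{1/2}$.
\end{lemma}
\begin{proof}
Suppose that $w(x_0)>0$ with $x_0\in B_{1/2}$. Take $\zeta\in C^\infty_c(B_{1/2})$ with $0\leq\zeta\leq\zeta(0)=1$. The function $w+(\sup w)\zeta(\cdot-x_0)$ has a global maximum at a point of $B_1$ where $w>0$. At this point, $0\leq-\lambda+\|L\zeta\|_{L^\infty}\sup w$, which is false if $c$ is small.
\end{proof}

\begin{lemma}\label{lem:BH}
Let $D$ be a Lipschitz domain with $0\in\de D$. There exists a bounded continuous $\phi\geq0$ which, near $0$, is positive and $L$-harmonic in $D$ and vanishes outside $D$, and which has the following property. Let $w\in L^\infty(\R^N)$. Assume that, near $0$, $w$ is continuous, $w=0$ outside $D$ and $Lw$ is bounded in $D$. Then $w/\phi$ is H\"older continuous in $\ov D$ near $0$. If moreover $w\geq0$ in $\R^N$ and $Lw\geq c>0$ in $D$ near $0$, then $(w/\phi)(0)>0$.
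\end{lemma}
\begin{proof}
Let $\phi$ be $L$-harmonic in $D\cap B_\varrho$, with $\varrho$ small, and let its exterior datum be a bump function $\phi_0\geq0$ supported outside $B_{2\varrho}$. Then $L(\phi-\phi_0)\geq c>0$ in $D\cap B_\varrho$. For small $\e$, Lemma \ref{lem:touch} applied to $\pm\e w-(\phi-\phi_0)$ gives $\e|w|\leq\phi$ in a ball $B$ centred at $0$.

By \cite[Theorem 1.3]{RS-BH}, the quotient of two nonnegative functions is H\"older continuous in $\ov D\cap B_{1/2}$, provided that they are normalized in $L^1_s$, vanish in $B_1\setminus D$ and have sufficiently small right hand sides in $D\cap B_1$. We apply this, after scaling, to $\phi+\e'w1_B$ and $\phi$, with $\e'$ small. The last statement follows from Lemma \ref{lem:touch} applied to $\e\phi-w$.
\end{proof}

Multiplying $u$ by a cut-off function and by a constant, we assume from now on that
\begin{equation}\label{eq:norm}
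\begin{gathered}
u\in C(\R^N),\qquad 0\leq u\leq1,\qquad u=0\ \text{ in }\R^N\setminus\Om,\\
\min\{Lu-f,u\}=0\ \text{ in }\Om\cap B_{3/2},\qquad\|f\|_{C^2(B_{3/2})}\leq1 .
\end{gathered}
\end{equation}
For $z\in\de\Om\cap B_{5/4}$ and $r>0$, we put
$$
v=\frac{u}{\delta^s},\qquad\mu=(Lu-f)1_{\Om\cap B_{3/2}},\qquad S_z(r)=r^{-1-s}\sup_{B_r(z)}u,\qquad d_z=\dist(z,\cF).
$$
We have $\mu u=0$. Since $Lu\leq0$ at the zeros of $u$, we also have $0\leq\mu\leq1$.

\section{A priori estimates}\label{s:apriori}
Rescaled solutions grow too fast for their tails to stay bounded. We therefore need an estimate which involves only the derivatives of the right hand side.

\begin{lemma}\label{lem:unit}
Let $D$ be admissible. Let $0\leq w\in C(\R^N)$ vanish outside $D$ and satisfy $\min\{Lw-g,w\}=0$ in $D\cap B_1$. Assume that $\|w\|_{L^\infty(\R^N)}+\|\nabla g\|_{C^1(B_1)}\leq1$ and that $w\not\equiv0$ in $B_{1/2}$. Then
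$$
\|g\|_{L^\infty(B_1)}+\|Lw\|_{L^\infty(D\cap B_1)}+\|w/\delta_D^s\|_{C^{s/2}(\ov D\cap B_{1/2})}\leq C .
$$
Moreover, if $x\in D\cap B_{1/4}$ and $t=\delta_D(x)$, then $|\nabla w|\leq Ct^{s-1}$ and $[\nabla w]_{C^s}\leq Ct^{-1}$ in $B_{t/4}(x)$.
\end{lemma}
\begin{proof}
Lemma \ref{lem:touch} gives $\sup_{B_1}g\geq-C$. Testing $g\leq Lw$ with a bump function supported in $D\cap B_1$ gives $\inf_{B_1}g\leq C$. Hence $|g|\leq C$. In $D\cap B_1$ we have $Lw=g$ where $w>0$, and $g\leq Lw\leq0$ where $w=0$. So $Lw$ is bounded and Lemma \ref{lem:known}(ii) applies. In particular $t^{-s}w(x+ty/2)\leq C(1+|y|)^s$ for all $y\in\R^N$. We conclude by applying Lemma \ref{lem:known}(i) to this function of $y$.
\end{proof}

We say that a triple $(z,r,A)$, with $z\in\de\Om\cap B_{5/4}$ and $0<r\leq\bar r$, is \emph{controlled} if
$$
A\geq r^{s/2}\qquad\text{and}\qquad S_z(R)\leq A(R/r)^{s/2}\quad\text{for all }R\geq r .
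$$
With such a triple we associate $D=(\Om-z)/r$ and
$$
\ti u(x)=\frac{u(z+rx)}{Ar^{1+s}},\qquad\ti\mu(x)=\frac{\mu(z+rx)}{Ar^{1-s}},\qquad\ti f(x)=\frac{f(z+rx)}{Ar^{1-s}} .
$$
Fix $\chi\in C^\infty_c(B_3)$ with $0\leq\chi\leq1$ and $\chi=1$ on $B_2$, and let $\chi_R=\chi(\cdot/R)$. For $1\leq R\leq\bar r/r$ we have
\begin{equation}\label{eq:cut}
L(\chi_R\ti u)=g_R+\ti\mu\quad\text{in }D\cap B_R,\qquad g_R(x):=\ti f(x)+\int(1-\chi_R(y))\ti u(y)K(x-y)\,dy .
\end{equation}
Now $\ti u(y)\leq(1+|y|)^{1+3s/2}$, and $|\nabla^j\ti f|\leq r^{s/2+j-1}$ in $B_R$ for $j=1,2$. It follows that $|\nabla^jg_R|\leq CR^{1-s/2-j}$ in $B_R$ for $j=1,2$. Therefore
\begin{equation}\label{eq:applies}
\text{Lemma \ref{lem:unit} applies to }\ cR^{-1-3s/2}(\chi_R\ti u)(R\,\cdot),\ \text{ unless $\ti u\equiv0$ in $B_{R/2}$.}
\end{equation}
In particular, if $\ti u\not\equiv0$ in $B_{R_0}$ for some $R_0\geq1$, then
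\begin{equation}\label{eq:mu}
\ti\mu(x)\leq C(R_0+|x|)^{1-s/2}\qquad\text{for all }x\in\R^N .
\end{equation}
To see this, take $R=2(R_0+|x|)$. If $R\leq\bar r/r$ we use \eqref{eq:applies}, and otherwise we use $\ti\mu\leq r^{s/2-1}$.

\section{Liouville theorem}\label{s:liouville}
We put $c_H=\frac{\Gamma(2+s)}{\Gamma(2-s)}\cA(e_N)$.

\begin{theorem}\label{th:liouville}
Let $U\in C(\R^N)\cap C^{1+s}_{loc}(H)$ and $m\in C(H)$ be nonnegative. Assume that $Um=0$, that $U=0$ outside $H$ and that $U(x)\leq(1+|x|)^{1+s}$. Assume also that, for every large integer $R$, there exists $g_R\in C^2(B_R)$ with
$$
L(\chi_RU)=g_R+m\quad\text{in }H\cap B_R,\qquad|\nabla^jg_R|\leq CR^{1-s-j}\quad\text{in }B_R,\quad j=1,2 .
$$
Then one of the following holds.
\begin{itemize}
\item[(a)] $U=k(x_N)_+^s+a(x_N)_+^{1+s}$ and $m=0$, with $k,a\geq0$.
\item[(b)] $U=a(x_N-\gamma_0)_+^{1+s}$ and $m=a\,c_H(\gamma_0-x_N)_+^{1-s}$, with $a,\gamma_0>0$.
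\item[(c)] $U=0$ and $m$ is a positive constant.
\end{itemize}
\end{theorem}
\begin{proof}
If $U\equiv0$, then $|\nabla m|\leq CR^{-s}$ in $H\cap B_R$, so $m$ is constant. Assume that $U\not\equiv0$. By Lemma \ref{lem:unit} and scaling, for all large $R$,
\begin{equation}\label{eq:gradU}
|\nabla U|\leq CR\,x_N^{s-1}\qquad\text{in }H\cap B_R .
\end{equation}

\emph{Step 1: the increments.} Fix $h\in\R^N$ with $h_N\leq0$ and put $W=U(\cdot+h)-U$. Constants may now depend on $h$. By \eqref{eq:gradU}, $\int_{B_R}|W|\leq CR^{N+s}$ for large $R$. The function
$$
(\chi_RU)(\cdot+h)-\chi_RU-W=(\chi_R(\cdot+h)-1)W+(\chi_R(\cdot+h)-\chi_R)U
$$
vanishes in $B_R$ and has $L^1_s$ norm $O(R^{-s})$. Letting $R\to\infty$ in the equation, we get
\begin{equation}\label{eq:LW}
LW(x)=m(x+h)-m(x)\qquad\text{whenever }x+h\in H .
\end{equation}
If $W(x)>0$, then $U(x+h)>0$, so that $x+h$ and $x$ belong to $H$ and $m(x+h)=0$. Hence $W_+$ vanishes outside $H$ and $LW_+\leq0$ in $\R^N$. Lemma \ref{lem:known}(iii), applied to $R^{-s}W_+(R\,\cdot)$ for large $R$, gives
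$$
\lambda:=\sup_H\,W_+/x_N^s<\infty .
$$

\emph{Step 2: $\lambda=0$.} We argue as in Caffarelli's lemma on the asymptotics of positive harmonic functions, see \cite[Chapter 11]{CS}. Suppose that $\lambda>0$. Put $W_R=R^{-s}W(R\,\cdot)$ and $Z_R=\lambda(x_N)_+^s-(W_R)_+$. Then $Z_R\geq0$ in $\R^N$ and $LZ_R\geq0$ in $H$.

Let $Q\subset\{x_N>3\}$ be compact and $y=(y',y_N)\in H$. For $R>|y|$, we use Lemma \ref{lem:known}(iv) in the unit ball centred at $(y'/R,1)$ and evaluate at $y/R$. This gives
$$
\int_QZ_R\leq C(Q)\,\frac{Z_R(y/R)}{(y_N/R)^s}=C(Q)\Big(\lambda-\frac{W_+(y)}{y_N^s}\Big).
$$
Since $y$ is arbitrary, $Z_R\to0$ in $L^1(Q)$. On $Q\cap\{W_R<0\}$ we have $Z_R\geq\lambda$, and $W_R$ is bounded on $Q$ by \eqref{eq:gradU}. Therefore $W_R\to\lambda x_N^s$ in $L^1(Q)$.

By \eqref{eq:gradU}, a subsequence of $U_R=R^{-1-s}U(R\,\cdot)$ converges locally uniformly in $H$ to a locally Lipschitz function $U_\infty\geq0$. Since $W_R=R(U_R(\cdot+h/R)-U_R)$, we obtain $h\cdot\nabla U_\infty=\lambda x_N^s\geq\lambda$ in $\{x_N>3\}$. As $h_N\leq0$, it follows that $U_\infty(4e_N-th)\to-\infty$ when $t\to\infty$. This is a contradiction.

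\emph{Step 3: the one dimensional problem.} We have shown that $U(\cdot+h)\leq U$ whenever $h_N\leq0$. So $U$ is a nondecreasing function of $x_N$ alone, and $\{U>0\}=\{x_N>\gamma_0\}$ for some $\gamma_0\geq0$. In this half-space $m=0$, and $|g_R|\leq CR^{1-s}$ by Lemma \ref{lem:unit}. The second estimate in Lemma \ref{lem:known}(ii) then gives
$$
\big|\nabla^2\big(U/(x_N-\gamma_0)^s\big)\big|\leq C/R\qquad\text{in }\{x_N>\gamma_0\}\cap B_{R/8}.
$$
Hence $U=k(x_N-\gamma_0)_+^s+a(x_N-\gamma_0)_+^{1+s}$, with $k,a\geq0$. If $\gamma_0=0$, this is (a). If $\gamma_0>0$, then $k=0$ because $U\in C^1(H)$. In this case we use that
$$
\int_{\R^{N-1}}K(y',1)\,dy'=\pi^{-1}\Gamma(1+2s)\sin(\pi s)\,\cA(e_N).
$$
Together with \eqref{eq:LW}, it gives, for $0<x_N<\gamma_0$,
$$
\de_Nm=L\de_NU=-a(1+s)\int(y_N-\gamma_0)_+^sK(x-y)\,dy=-a(1-s)c_H(\gamma_0-x_N)^{-s}.
$$
Since $m=0$ on $\{x_N\geq\gamma_0\}$, we get (b).
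\end{proof}

\subsection{Limits of rescaled solutions}
\begin{proposition}\label{prop:blow}
Let $u_i$ satisfy \eqref{eq:norm} and let $(z_i,r_i,A_i)$ be controlled for $u_i$, with $r_i\to0$ and $n(z_i)\to e_N$. Assume that $\ti u_i\not\equiv0$ in a fixed ball and that $\limsup_i\sup_{B_R}\ti u_i\leq R^{1+s}$ for all $R\geq1$. Then, along a subsequence, $\ti u_i\to U$ in $C_{loc}(\R^N)\cap C^1_{loc}(H)$ and $\ti\mu_i\to m$ in $C_{loc}(H)$, where $(U,m)$ is as in Theorem \ref{th:liouville}. Moreover, for large $i$, the following holds.
\begin{itemize}
\item[(i)] In case {\rm(a)} with $k>0$, we have $\ti u_i>0$ in $D_i\cap B_1$.
\item[(ii)] In case {\rm(b)}, $\ti u_i$ vanishes on any given compact subset of $\{x_N<\gamma_0\}$. In case {\rm(c)}, the same is true with $\gamma_0=\infty$.
\end{itemize}
\end{proposition}
\begin{proof}
The sets $D_i$ converge smoothly to $H$ on compact sets. By \eqref{eq:applies} and a diagonal argument, we may assume that $\ti u_i\to U$ in $C_{loc}(\R^N)$, with local $C^{1+s}$ bounds in $H$. We may also assume that the functions $g_{R,i}$ in \eqref{eq:cut} converge in $C^1(B_R)$ to some $g_R$, for each large integer $R$. Then $\ti\mu_i$ converges in $C_{loc}(H)$. Since $\nabla\ti f_i\to0$, dominated convergence gives
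\begin{equation}\label{eq:gR}
\nabla g_R(x)=\int(1-\chi_R(y))U(y)\nabla K(x-y)\,dy .
\end{equation}
Hence Theorem \ref{th:liouville} applies. Statement (i) follows from the uniform $C^{s/2}$ bound on $\ti u_i/\delta_{D_i}^s$.

For (ii), let $x_0\in\ov H$ and let $B=B_{2\tau}(x_0)$ have its closure in $\{x_N<\gamma_0\}\cap B_R$. In $\{\ti u_i>0\}\cap B_\tau(x_0)$,
$$
L(\ti u_i1_B)(x)=g_{R,i}(x)+\int_{\R^N\setminus B}\chi_R(y)\ti u_i(y)K(x-y)\,dy .
$$
The right hand side converges uniformly on $\ov{B_\tau(x_0)}$ to the continuous function $g_R-L(\chi_RU)$. In $H\cap B_\tau(x_0)$ this function equals $-m\leq-c<0$. Since $\sup_B\ti u_i\to0$, Lemma \ref{lem:touch} gives $\ti u_i=0$ in $B_{\tau/2}(x_0)$ for large $i$. A covering argument completes the proof.
\end{proof}

\section{Regularity estimates near the fixed boundary}\label{s:reg}
\subsection{The approximating profiles}
Let $G$ be the Green function of $L$ in $\Om$ and $\cG(x,y)=G(x,y)\delta^{-s}(x)\delta^{-s}(y)\geq0$. By Lemma \ref{lem:green} below,
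\begin{equation}\label{eq:G}
|\nabla^j_x\cG(x,y)|\leq C|x-y|^{-N-j}\qquad\text{for }x\neq y\in\ov\Om,\quad j=0,1,2 .
\end{equation}
We put $d\nu=\delta^s\mu\,dy$ and write
\begin{equation}\label{eq:rep}
v(x)=v_0(x)+\int\cG(x,y)\,d\nu(y).
\end{equation}
Then $L(\delta^sv_0)=f$ in $\Om\cap B_{3/2}$, so that $\|v_0\|_{C^2(\ov\Om\cap B_{5/4})}\leq C$ by Lemma \ref{lem:known}(ii).

Let $z\in\de\Om\cap B_{9/8}$, and let $\nabla^\top$ denote the component of the gradient orthogonal to $n(z)$. We use the modified Taylor polynomial
$$
P\varphi(x)=\varphi(z)+\nabla^\top\varphi(z)\cdot(x-z)+(n(z)\cdot\nabla\varphi(z))\,\delta(x).
$$
Since $|\delta(x)-n(z)\cdot(x-z)|\leq C|x-z|^2$ in $\Om$, there exists $C_*=C_*(L,\Om)$ such that
\begin{equation}\label{eq:F}
|v_0-Pv_0|\leq F|x-z|^2\qquad\text{in }\Om\cap B_{\bar r}(z)
\end{equation}
holds with $F=C_*$. In what follows, $F$ is any number in $(0,C_*]$ for which \eqref{eq:F} holds, and no constant depends on this choice. For $r\leq\bar r$ we define $k(r),a(r)\in\R$, $b(r)\perp n(z)$ and $E(r)>0$ by
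\begin{align*}
\ell_r(x)&=Pv_0(x)+\int_{\Om\setminus B_r(z)}\big(P\cG(\cdot,y)\big)(x)\,d\nu(y)=:k(r)+b(r)\cdot(x-z)+a(r)\delta(x),\\
E(r)&=rF+r\int\max(|y-z|,r)^{-N-2}\,d\nu(y).
\end{align*}
By \eqref{eq:G} and Taylor's formula,
\begin{equation}\label{eq:exp}
\Big|v(x)-\ell_r(x)-\int_{B_r(z)}\cG(x,y)\,d\nu(y)\Big|\leq CrE(r)\qquad\text{for }x\in\Om\cap\ov{B_{r/2}(z)} .
\end{equation}
We fix $\theta=8^{-N-3}$. For $\theta r\leq r'\leq r$, \eqref{eq:G} also gives
\begin{equation}\label{eq:incr}
\frac{|k(r')-k(r)|}{r}+|b(r')-b(r)|+|a(r')-a(r)|\leq C\frac{\nu(B_r(z))}{r^{N+1}}\leq CE(r).
\end{equation}
Finally, splitting the integral in $E(\theta r)$ at $|y-z|=r/8$, we get
\begin{equation}\label{eq:Edecay}
E(\theta r)\leq\tfrac18E(r)+Cr^{-N-1}\nu(B_{r/8}(z)).
\end{equation}

\begin{lemma}\label{lem:close}
For every $\eta>0$ there exist $\alpha\in(0,s/2)$ and $M\geq1/\bar r$ with the following property. Suppose that $Md_z\leq r\leq1/M$, $A\geq r^{s/2}$ and $S_z(R)\leq A(R/r)^\alpha$ for all $R\geq r$. Then
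$$
\frac{|k(r)|}{r}+|b(r)|+E(r)+|a(r)-S_z(r)|+r^{-1-s}\sup_{B_r(z)}|u-a(r)\delta^{1+s}|\leq\eta A .
$$
\end{lemma}
\begin{proof}
If not, there are counterexamples with $\alpha_i\to0$ and $M_i\to\infty$. Proposition \ref{prop:blow} applies to a subsequence. The functions $\ti u_i$ have free boundary points in $D_i$ which tend to $0$. So statements (i) and (ii) of that proposition leave only the case $U=a(x_N)_+^{1+s}$, $a\geq0$, $m=0$. By \eqref{eq:mu} and dominated convergence,
$$
\frac{E(r_i)}{A_i}\leq C_*r_i^{1-s/2}+\int\max(|y|,1)^{-N-2}\delta_{D_i}^s(y)\ti\mu_i(y)\,dy\to0 .
$$
For $x\in H\cap B_{1/2}$, we evaluate \eqref{eq:exp} at $z_i+r_ix$ and divide by $A_ir_i$. The integral term is then at most $C\delta_{D_i}^{-s}(x)\int_{B_1}|x-y|^{2s-N}\ti\mu_i(y)\,dy$, which tends to $0$. Hence
$$
A_i^{-1}\big(k(r_i)/r_i+b(r_i)\cdot x+a(r_i)\delta_{D_i}(x)\big)\to ax_N\qquad\text{for all }x\in H\cap B_{1/2}.
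$$
It follows that $k(r_i)/(A_ir_i)\to0$, $b(r_i)/A_i\to0$ and $a(r_i)/A_i\to a$. Since $\ti u_i\to U$ uniformly in $B_1$, we reach a contradiction.
\end{proof}

\subsection{The boundary layer}
We put $C_0=4\theta^{-1-s}$. When $a(r)>0$, we let
$$
\e(r)=\frac{|k(r)|/r+|b(r)|+E(r)}{a(r)},\qquad\rho(r)=r\,\e(r).
$$
We say that $r$ is a \emph{flat scale} at $z$ if $a(r)>0$, the triple $(z,r,C_0a(r))$ is controlled and $\e(r)\leq\e_0$. Here $\e_0=\e_0(L,\Om)$ is a small constant. We omit the argument $r$ when it is clear.

A \emph{tilted sequence} is a sequence of solutions $u_i$, points $z_i$ and flat scales $r_i$ along which, in suitable coordinates,
$$
r_i\to0,\qquad\e_i\to0,\qquad\frac{|k_i|/r_i+E_i}{|b_i|}\to0,\qquad n(z_i)\to e_N,\qquad-\frac{b_i}{|b_i|}\to e .
$$

\begin{lemma}\label{lem:layer}
{\rm(i)} Let $r$ be a flat scale at $z$. Then $u>0$ in $B_{r/2}(z)\cap\{\delta>C\rho\}$, and
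$$
\mu\leq Ca\rho^{1-s}\quad\text{in }B_{r/8}(z),\qquad\nu(B_{r/8}(z))\leq Ca\e^2r^{N+1}.
$$
{\rm(ii)} Consider a tilted sequence and points $\xi_i\in\de\Om$ with $(\xi_i-z_i)/r_i\to\omega\in B_{1/4}$. Put $\gamma_0=(e\cdot\omega)_+/(1+s)$. Then
$$
\frac{\mu_i(\xi_i+\rho_ix)}{a_i\rho_i^{1-s}}\to c_H(\gamma_0-x_N)_+^{1-s}\qquad\text{in }C_{loc}(H).
$$
For large $i$, the function $u_i(\xi_i+\rho_i\,\cdot)$ is positive on any given compact subset of $\{x_N>\gamma_0\}$ and vanishes on any given compact subset of $\{x_N<\gamma_0\}$.
\end{lemma}
\begin{proof}
(i) Let $w(x)=\int_{B_{r/2}(z)}G(x,y)\mu(y)\,dy\geq0$. By \eqref{eq:exp},
$$
v\geq a\delta-Ca\rho+w/\delta^s\qquad\text{in }\Om\cap\ov{B_{r/2}(z)}.
$$
At the zeros of $u$ in this set we thus have $\delta\leq C\rho$ and $w\leq Ca\rho^{1+s}$. The function $w$ is continuous, vanishes outside $\Om$ and is $L$-harmonic in the rest of $\Om$. By the maximum principle and \eqref{eq:exp},
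\begin{equation}\label{eq:w}
0\leq w\leq Ca\rho^{1+s}\quad\text{in }\R^N,\qquad|u-\delta^s\ell_r-w|\leq CrE\delta^s\quad\text{in }B_{r/3}(z).
\end{equation}
For the second estimate we used that $B_r(z)\setminus B_{r/2}(z)$ contributes at most $Cr^{-N}\nu(B_r(z))\leq CrE$ to the integral in \eqref{eq:exp}.

It follows that $u\leq Ca(\delta+\rho)^{1+s}$ in $B_{r/3}(z)$. Let $\xi\in\de\Om\cap B_{r/4}(z)$. Then $S_\xi(R)\leq Ca$ for $\rho\leq R\leq r/12$. For $R\geq r/12$ we have $S_\xi(R)\leq CS_z(12R)\leq Ca(R/r)^{s/2}$. So $(\xi,\rho,Ca)$ is controlled. If $\e_0$ is small, we also have $u\not\equiv0$ in $B_{2C\rho}(\xi)$. Now \eqref{eq:mu} gives $\mu\leq C'a\rho^{1-s}$ in $B_{2C\rho}(\xi)$. These balls cover $\{\mu>0\}\cap B_{r/8}(z)$. This set has measure at most $C\rho r^{N-1}$ and $\delta\leq C\rho$ on it, so (i) follows.

(ii) By the above bounds, Proposition \ref{prop:blow} applies to the triples $(\xi_i,\rho_i,Ca_i)$. Let $U$ be a subsequential limit of $u_i(\xi_i+\rho_i\,\cdot)/(a_i\rho_i^{1+s})$. Since $a_i\rho_i=(1+o(1))|b_i|r_i$, we get from \eqref{eq:w} that
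$$
0\leq U-x_N^s(x_N-e\cdot\omega)\leq C\qquad\text{in }H .
$$
We compare the terms of order $x_N^{1+s}$ and $x_N^s$ at infinity with the list in Theorem \ref{th:liouville}. If $e\cdot\omega\leq0$, then $U=x_N^s(x_N-e\cdot\omega)$ in $H$. If $e\cdot\omega>0$, then $U=(x_N-\gamma_0)_+^{1+s}$. The limit is thus unique, and the conclusions follow from Proposition \ref{prop:blow}.
\end{proof}

The next result shows that the mass in the layer reduces the tilt $b$.

\begin{proposition}\label{prop:drift}
Along a tilted sequence,
\begin{equation}\label{eq:drift}
\frac{a_i}{|b_i|^2}\big(|b(\theta r_i)|-|b(\theta^2r_i)|\big)\to\frac{|\log\theta|}{1+s}\,\Lambda(e_N,e).
\end{equation}
Moreover, there exist $\e_1,c,C>0$ such that, at every flat scale with $r\leq\e_1$ and $\e\leq\e_1$,
\begin{equation}\label{eq:lyap}
c|b|^2\leq a\big(|b(\theta r)|-|b(\theta^2r)|\big)+C\big(|k|/r+E\big)^2 .
\end{equation}
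\end{proposition}
\begin{proof}
By definition,
$$
b(\theta^2r_i)-b(\theta r_i)=\int_{\theta^2r_i\leq|y-z_i|<\theta r_i}\nabla^\top_x\cG(z_i,y)\,\delta^s(y)\mu_i(y)\,dy .
$$
We write $y=\xi+\rho_it\,n(\xi)$, where $\xi\in\de\Om$ and $\xi-z_i$ has tangential projection $r_i\omega$. Then $dy=(1+o(1))\rho_ir_i^{N-1}dt\,d\omega$. By Lemma \ref{lem:layer}(i), only $t\leq C$ contributes, and $\mu_i/(a_i\rho_i^{1-s})$ is bounded.

Put $p(\omega)=\cG_{e_N}(0,\omega)$ for $\omega\in\de H\setminus\{0\}$. It is homogeneous of degree $-N$, and $\cG_{e_N}(x,\omega)=p(\omega-x)$ for $x\in\de H$. By Lemma \ref{lem:green}, $r_i^{N+1}\nabla_x^\top\cG(z_i,y)\to-\nabla p(\omega)$. With $\gamma_0$ as in Lemma \ref{lem:layer}(ii), we have
$$
\int_0^{\gamma_0}t^s\,c_H(\gamma_0-t)^{1-s}\,dt=\frac{\Gamma(1+s)^2\cA(e_N)}{2(1+s)}\,(e\cdot\omega)_+^2 .
$$
Let $T=\{\omega\in\de H:\theta^2<|\omega|<\theta\}$. Lemma \ref{lem:layer}(ii) and dominated convergence give
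$$
\frac{b(\theta^2r_i)-b(\theta r_i)}{a_i\e_i^2}\to-\frac{\Gamma(1+s)^2\cA(e_N)}{2(1+s)}\int_T\nabla p(\omega)\,(e\cdot\omega)_+^2\,d\omega .
$$
We integrate by parts. The function $p(\omega)(e\cdot\omega)_+^2$ is homogeneous of degree $2-N$ on $\R^{N-1}$, so the two boundary terms cancel. The limit is therefore
$$
\frac{\Gamma(1+s)^2\cA(e_N)}{1+s}\Big(\int_Tp(\omega)(e\cdot\omega)_+\,d\omega\Big)e=\frac{|\log\theta|}{1+s}\,\Lambda(e_N,e)\,e .
$$
Now $a_i\e_i^2=(1+o(1))|b_i|^2/a_i=o(|b_i|)$, and $b(\theta r_i)=-|b_i|(e+o(1))$ by \eqref{eq:incr}. This proves \eqref{eq:drift}.

By Lemma \ref{lem:green}, $\Lambda$ has a positive minimum. Arguing by contradiction with \eqref{eq:drift}, we find $\e_1,c>0$ such that \eqref{eq:lyap} holds whenever also $|k|/r+E\leq\e_1|b|$. If instead $|k|/r+E>\e_1|b|$, then \eqref{eq:incr} and Lemma \ref{lem:layer}(i) give
$$
|b|^2+a|b(\theta r)-b(\theta^2r)|\leq Ca^2\e^2\leq C(|k|/r+E)^2,
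$$
and \eqref{eq:lyap} holds again.
\end{proof}

\subsection{The iteration}
Let $\eta=\eta(L,\Om)>0$ be small, as required in the next proof and in Lemma \ref{lem:seq}. We fix $\alpha$ and $M\geq1/\e_1$ by Lemma \ref{lem:close}, applied with $\theta^{1+s}\eta/2$ in place of $\eta$. We say that $r_0$ is a \emph{good scale} at $z$ if $Md_z\leq r_0\leq1/M$ and
$$
A_0:=S_z(r_0)\geq r_0^{s/2},\qquad S_z(R)\leq2A_0(R/r_0)^\alpha\quad\text{for all }R\geq r_0 .
$$
Given a good scale, we put $r_j=\theta^jr_0$ and
$$
\kappa_j=\frac{|k(r_j)|}{A_0r_j},\qquad\beta_j=\frac{|b(r_j)|}{A_0},\qquad E_j=\frac{E(r_j)}{A_0},\qquad\sigma_j=\kappa_j+\beta_j+E_j .
$$

\begin{proposition}\label{prop:iter}
Let $r_0$ be a good scale at $z$ and let $r_J\geq Md_z$. Then $r_J$ is a flat scale, and
$$
\sigma_J\leq\eta,\qquad a(r_J),\,S_z(r_J)\in[A_0/2,\,2A_0],\qquad\sum_{j<J}E_j\leq C\eta .
$$
Moreover, with $C$ independent of $\eta$, we have for all $j<J$
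\begin{equation}\label{eq:system}
E_{j+1}\leq\tfrac18E_j+C\sigma_j^2,\qquad|\beta_{j+1}-\beta_j|\leq CE_j,\qquad\kappa_j\leq\tfrac18\kappa_{j+1}+CE_j .
\end{equation}
\end{proposition}
\begin{proof}
We argue by induction, assuming the result for all indices smaller than $J$. Then $S_z(R)\leq A:=2\theta^{-1-s}A_0$ for $r_J\leq R\leq r_0$. So Lemma \ref{lem:close} applies at each $r_j$, $j\leq J$, with this value of $A$. It gives
\begin{equation}\label{eq:small}
\sigma_j\leq\eta,\qquad|a(r_j)-S_z(r_j)|\leq\eta A_0\qquad\text{for }j\leq J .
\end{equation}
For $j<J$, the scale $r_j$ is flat and $\e(r_j)\leq2\sigma_j\leq2\eta$. Thus \eqref{eq:system} follows from \eqref{eq:incr}, \eqref{eq:Edecay} and Lemma \ref{lem:layer}(i). In addition, \eqref{eq:lyap} gives
$$
c\beta_j^2\leq\beta_{j+1}-\beta_{j+2}+C(\kappa_j+E_j)^2\qquad\text{for }j<J .
$$
Put $\Sigma=\sum_{j<J}E_j$. We sum these inequalities over $j<J$ and use \eqref{eq:small}. We obtain, in turn,
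$$
\sum_{j<J}\kappa_j\leq C(\eta+\Sigma),\qquad\sum_{j<J}\sigma_j^2\leq C\eta+C\eta\sum_{j<J}(\kappa_j+E_j)\leq C\eta(1+\Sigma),
$$
and
$$
\Sigma\leq2E_0+C\sum_{j<J}\sigma_j^2\leq C\eta(1+\Sigma).
$$
For small $\eta$, this gives $\Sigma\leq C\eta$. Then $|a(r_J)-a(r_0)|\leq C\eta A_0$ by \eqref{eq:incr}. By \eqref{eq:small}, both $a(r_J)$ and $S_z(r_J)$ lie within $C\eta A_0\leq A_0/2$ of $A_0$. Finally $C_0a(r_J)\geq A$ and $\e(r_J)\leq2\eta\leq\e_0$, so $r_J$ is flat.
\end{proof}

\begin{corollary}\label{cor:growth}
Let $z\in\de\Om\cap B_{9/8}$. Then $S_z(r)\leq C$ for all $r>0$ with $r\geq d_z$. If $d_z=0$, then either $S_z(r)\leq Cr^\alpha$ for all $r>0$, or there is a good scale at $z$.
\end{corollary}
\begin{proof}
Let $\Theta=2M^{1+s+\alpha}$. Since $u\leq1$, we have $S_z(r)<\Theta r^\alpha$ for $r\geq1/M$, and $S_z(r)\leq1$ for $r\geq1$. Suppose that $S_z(r)\geq\Theta r^\alpha$ for some $r\geq Md_z$. The largest such $r$ is a good scale, with $A_0\leq\Theta$, and Proposition \ref{prop:iter} applies. So in every case $S_z(r)\leq C$ for $r\geq Md_z$. For $d_z\leq r\leq Md_z$ we use that $S_z(r)\leq M^{1+s}S_z(Mr)$.
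\end{proof}

\section{Proof of the main results}\label{s:proofs}
\begin{proof}[Proof of Theorem \ref{th:1} (completed)]
The function $v$ is bounded in $\Om\cap B_{5/4}$ by Lemma \ref{lem:known}(ii). Let $x\in\Om\cap B_{17/16}$ and $t=\dist(x,\de\Om)$. By Lemma \ref{lem:known}(i), we only need to consider $t<\bar r/8$. We claim that
\begin{equation}\label{eq:v}
\|\nabla v\|_{L^\infty(B_{t/4}(x))}+t^s[\nabla v]_{C^s(B_{t/4}(x))}\leq C .
\end{equation}
Let $z$ be the projection of $x$ on $\de\Om$.

If $d_z\leq8t$, then $(z,8t,C)$ is controlled by Corollary \ref{cor:growth}. By \eqref{eq:applies} with $R=1$, we have $u\leq Ct^{1+s}$, $|\nabla u|\leq Ct^s$ and $[\nabla u]_{C^s}\leq C$ in $B_{t/4}(x)$. This gives \eqref{eq:v}.

If $d_z>8t$, we put $r=\min(d_z,\bar r)>8t$. The triple $(z,r,C)$ is controlled. The set $\Om\cap B_r(z)$ is connected and does not meet $\cF$, so either $u\equiv0$ or $u>0$ on it. In the second case $L(\chi_1\ti u)=g_1$ in $D\cap B_1$, with $\|g_1\|_{C^2(B_1)}\leq C$ by \eqref{eq:applies}. Lemma \ref{lem:known}(ii) gives $|\nabla v|+r|\nabla^2v|\leq C$ in $\Om\cap B_{r/2}(z)$, and \eqref{eq:v} follows.
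\end{proof}

In the next two proofs, constants may depend on $u$ and on the contact point.

\begin{proof}[Proof of Theorem \ref{th:2} (completed)]
\emph{Step 1: the dichotomy.} If (i) fails, there is a good scale at $z$ by Corollary \ref{cor:growth}. By Proposition \ref{prop:iter} and \eqref{eq:incr}, $a(r)$ tends to some $a_z>0$ as $r\to0$. Since $S_z$ is bounded and $d_z=0$, Lemma \ref{lem:close} applies at small scales with an arbitrarily small parameter. This proves (ii), and it also shows that
\begin{equation}\label{eq:tozero}
|k(r)|/r+|b(r)|+E(r)\to0,\qquad S_z(r)\to a_z\qquad\text{as }r\to0 .
\end{equation}
We can therefore choose $r_0\leq1/M$ such that $S_z(r_0)>2r_0^{s/2}$ and $S_z(R)\leq\frac32S_z(r_0)(R/r_0)^\alpha$ for all $R\geq r_0$. By continuity, $r_0$ is a good scale at every $z'\in\de\Om$ close to $z$. In particular, all contact points near $z$ are regular.

\emph{Step 2: interior free boundary points near $z$.} We use directional monotonicity, as in \cite{CRS}. Let $x_i\in\cF\cap\Om$ with $x_i\to z$. Write $x_i=z_i+t_in(z_i)$ and take $n(z)=e_N$. Since $d_{z_i}\leq t_i$, Corollary \ref{cor:growth} allows us to apply Proposition \ref{prop:blow} to $(z_i,t_i,C)$.

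By Step 1 and Proposition \ref{prop:iter}, $S_{z_i}(r)\geq c>0$ for some $r\in[Mt_i,Mt_i/\theta]$. So $U\not\equiv0$. The points $n(z_i)$ tend to $e_N$ and lie on the free boundary of $\ti u_i$. Hence $U=a(x_N-1)_+^{1+s}$ with $a>0$, by Proposition \ref{prop:blow}(ii). By the same statement, $\ti u_i\to U$ in $C^1_{loc}(\R^N)$.

Fix $\lambda\in(0,1)$ and a large integer $R$. Let $B=B_{1/2}(e_N)$. For a unit vector $e$ with $e\cdot e_N\geq\lambda$, put $w_i=1_B\,\de_e\ti u_i$. In $\{\ti u_i>0\}\cap B_{1/4}(e_N)$ we have
$$
Lw_i(x)=\de_eg_{R,i}(x)+\int_{\R^N\setminus B}\de_e(\chi_R\ti u_i)(y)K(x-y)\,dy .
$$
By \eqref{eq:gR}, the right hand side converges, uniformly in $x$ and $e$, to
$$
\int_{\R^N\setminus B}\de_eU(y)K(x-y)\,dy\geq c\lambda .
$$
Moreover $w_i\geq-o(1)$, and $w_i=0$ where $\ti u_i=0$. Lemma \ref{lem:touch}, applied to $-w_i$, gives $\de_e\ti u_i\geq0$ in $B_{1/8}(e_N)$ for all such $e$ and all large $i$. So, near $n(z_i)$, the set $\{\ti u_i>0\}$ is a Lipschitz epigraph with constant at most $\lambda/\sqrt{1-\lambda^2}$.

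For $e=e_N$, we also have $0<c\leq L(w_i)_+\leq C$ in $\{\ti u_i>0\}\cap B_{1/16}(e_N)$. By Lemma \ref{lem:BH}, $\nabla\ti u_i/\de_N\ti u_i$ is then H\"older continuous up to the free boundary near $n(z_i)$. The level sets of $\ti u_i$ thus have uniformly H\"older continuous normals, and the free boundary is of class $C^1$ there. Finally, monotonicity and Proposition \ref{prop:blow}(ii) show that $\ti u_i=0$ on the segment $[0,n(z_i)]$.

The sequence $x_i$ and the number $\lambda$ were arbitrary. We conclude that every $x=\xi+tn(\xi)\in\cF\cap\Om$ close to $z$ has the following two properties.
\begin{itemize}
\item[(P1)] $u=0$ on the segment $[\xi,x]$.
\item[(P2)] Near $x$, $\{u>0\}$ is a $C^1$ domain. Its interior normal at $x$ tends to $n(z)$ as $x\to z$.
\end{itemize}

\emph{Step 3: the graph.} By (ii), $u(z+tn(z))>0$ for $0<t\leq t_0$, with $t_0$ small. Then $u(\xi+t_0n(\xi))>0$ for $\xi$ near $z$. By (P1) and (P2), the segment $\{\xi+tn(\xi):0<t<t_0\}$ contains at most one point of $\cF$. We let $\gamma(\xi)$ be the height of this point, and $\gamma(\xi)=0$ if there is none. Then \eqref{eq:graph} holds.

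By (P2) and the implicit function theorem, $\{\gamma>0\}$ is open and $\gamma$ is $C^1$ on it. Since $\{u=0\}$ is closed, $\gamma$ is upper semicontinuous, and hence continuous. Any $z'\in\de\{\gamma>0\}$ near $z$ is a contact point, and it is regular by Step 1. Property (P2) at $z'$ gives $\nabla\gamma(\xi)\to0$ as $\xi\to z'$ with $\gamma(\xi)>0$. Therefore $\gamma\in C^1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:3} (completed)]
Take any good scale $r_0$ at $z$. By Proposition \ref{prop:iter}, \eqref{eq:tozero} and Lemma \ref{lem:seq} below, either $\sigma_j=O(2^{-j})$ or $\kappa_j+E_j=o(\beta_j)$.

\emph{Case 1: $\sigma_j=O(2^{-j})$.} Then $\sigma_j\leq Cr_j^\tau$ for some irrational $\tau\in(0,1)$. Lemma \ref{lem:layer}(i) gives $\nu(B_r(z))\leq Cr^{N+1+2\tau}$, and so $E(r)\leq Cr^{\min(2\tau,1)}$. Since $k(r)$ and $b(r)$ tend to zero, summing the first inequality in \eqref{eq:incr} gives $|k(r)|/r+|b(r)|\leq Cr^{2\tau}$. We may thus replace $\tau$ by $\min(2\tau,1)$. After finitely many steps, $\sigma_j\leq Cr_j$. Then $\rho(r_j)\leq Cr_j^2$, and Lemma \ref{lem:layer}(i) yields $\gamma(\xi)\leq C|\xi-z|^2$.

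\emph{Case 2: $\kappa_j+E_j=o(\beta_j)$.} For large $j$, put
$$
p_j=\frac{|b(r_j)|}{(1+s)a_z},\qquad e^j=-\frac{b(r_j)}{|b(r_j)|}.
$$
By \eqref{eq:system}, $p_{j+1}/p_j\to1$. Every subsequence of the scales $r_j$ has a tilted subsequence. So \eqref{eq:drift} and the continuity of $\Lambda$ give
\begin{equation}\label{eq:ode}
\frac1{p_{j+2}}-\frac1{p_{j+1}}=|\log\theta|\,\Lambda(n(z),e^j)+o(1).
\end{equation}
In particular $p_j$ is comparable to $1/j$.

We claim that $e^j$ converges. Let $d$ be the signed distance to $\de\Om$ and let $\zeta$ be a cut-off function with small support, equal to $1$ near $z$. For $h\perp n(z)$, put $X=\zeta\,(h-(h\cdot\nabla d)\nabla d)$. By Theorem \ref{th:1}, the function $X\cdot\nabla u=\delta^sX\cdot\nabla v$ is continuous, and it vanishes outside $\{u>0\}$. By Theorem \ref{th:2} and Lemma \ref{lem:comm} below, Lemma \ref{lem:BH} applies to it in the domain $\{u>0\}$. Here $\phi\leq C\delta^s$ near $z$, by Lemma \ref{lem:known}(iii).

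At the points $x_j=z+\frac14r_jn(z)$ we have $X=h$. We let $h$ run through a basis of $n(z)^\perp$, and we find a vector $q$ and $\tau>0$ such that
$$
\nabla^\top v(x_j)=\lambda_j\big(q+O(r_j^\tau)\big),\qquad0<\lambda_j:=\phi(x_j)/\delta^s(x_j)\leq C .
$$
On the other hand, for large $j$ the support of $\nu$ does not meet $B_{r_j/8}(x_j)$, by Lemma \ref{lem:layer}(i). Differentiating \eqref{eq:rep} and using \eqref{eq:G}, we get
$$
\nabla^\top v(x_j)=b(r_j)+O(E(r_j)+r_j).
$$
Since $|b(r_j)|\geq c/j$ and $E(r_j)=o(|b(r_j)|)$, it follows that $b(r_j)=\lambda_jq+o(|b(r_j)|)$. Hence $q\neq0$ and $e^j\to e:=-q/|q|$, as claimed.

Now \eqref{eq:ode} gives $p_j|\log r_j|\to1/\Lambda(n(z),e)$. Let $\xi\to z$ along a sequence in $\de\Om\setminus\{z\}$, and choose $j$ with $\theta^2r_j\leq|\xi-z|<\theta r_j$. Along a subsequence, $(\xi-z)/r_j\to\omega$. By Lemma \ref{lem:layer}(ii) and \eqref{eq:graph},
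$$
\frac{\gamma(\xi)}{\rho(r_j)}\to\frac{(e\cdot\omega)_+}{1+s},\qquad\text{while}\qquad\rho(r_j)=(1+s+o(1))\,p_jr_j .
$$
This proves \eqref{eq:loglaw}.

Finally, for $L=(-\Delta)^s$, the classical formula of M. Riesz (see \cite{BGR}) reads
$$
G_{e_N}(x,y)=\frac{\Gamma(N/2)}{4^s\pi^{N/2}\Gamma(s)^2}\,|x-y|^{2s-N}\int_0^{4x_Ny_N/|x-y|^2}\frac{t^{s-1}}{(1+t)^{N/2}}\,dt .
$$
So $\cG_n(0,\omega)=\Gamma(N/2)/(s\Gamma(s)^2\pi^{N/2})$ for $|\omega|=1$, $\omega\perp n$. Since $\int_{S^{N-2}}(\omega_1)_+=\pi^{N/2-1}/\Gamma(N/2)$, we get $\Lambda=s/\pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:4} (completed)]
By scaling we may assume that $\ov\Om\subset B_1$. Choose $\psi\in C^\infty(\R^N)$ and a short curve in $\de\Om$, with endpoints $\xi_\pm$, such that $\pm\psi(\xi_\pm)>0$ and the tangential gradient of $\psi$ does not vanish on the curve. For small $\lambda>0$, put
$$
v_0=c_*(\delta+\lambda\psi),\qquad f=L(\delta^sv_0)\quad\text{in }\Om .
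$$
By \cite[Corollary 2.3]{AR}, $f$ extends to a smooth function on $\R^N$, with bounds independent of $\lambda$. Let $u$ be the solution of the obstacle problem in $\Om$. It exists and is continuous, see \cite{KKP}. We fix $c_*>0$, independent of $\lambda$, so that \eqref{eq:norm} holds. Then \eqref{eq:rep} holds with this $v_0$. Since $P\delta=\delta$, we may take $F=C\lambda$ in \eqref{eq:F}.

Let $w=u-\delta^sv_0=\int G(\cdot,y)\mu(y)\,dy\geq0$. At the zeros of $u$ in $\Om$ we have $\delta\leq C\lambda$ and $w\leq C\lambda^{1+s}$. By the maximum principle, $w\leq C\lambda^{1+s}$ everywhere. So $S_\xi(r)\leq C$ for all $\xi\in\de\Om$ and $r\geq\lambda$. Now \eqref{eq:mu} gives $\mu\leq C\lambda^{1-s}$, and hence
\begin{equation}\label{eq:mass}
\nu(\Om)\leq C\lambda^2 .
\end{equation}
Clearly $u>0$ in $\Om$ near $\xi_+$. As $\lambda\to0$, any limit of $u(\xi_-+\lambda\,\cdot)/(c_*\lambda^{1+s})$ differs from $x_N^s(x_N+\psi(\xi_-))$ by a bounded function in $H$, where $n(\xi_-)=e_N$. Such a limit is of type (b). So, for small $\lambda$, $u=0$ near $\xi_-$ by Proposition \ref{prop:blow}(ii). By connectedness, the curve contains a contact point $z$.

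We fix a small $r_0$, independent of $\lambda$. Since $|u-c_*\delta^{1+s}|\leq C\lambda$ and $\delta(x)\leq|x-z|$, the scale $r_0$ is good at $z$ when $\lambda$ is small. In particular $z$ is regular. By \eqref{eq:mass},
$$
|b(r_0)|\geq c\lambda-C\lambda^2r_0^{-N-1},\qquad E(r_0)\leq C\lambda r_0+C\lambda^2r_0^{-N-1}.
$$
Choosing first $r_0$ and then $\lambda$ small, we get $E_0\leq\eta\beta_0$. By Lemma \ref{lem:seq}, we are in Case 2 of the previous proof, and \eqref{eq:loglaw} holds.
\end{proof}

\section{Appendix}\label{s:app}
\subsection{The Green function}
\begin{lemma}\label{lem:green}
The estimate \eqref{eq:G} holds. Let $z_i\in\de\Om$, $n(z_i)\to n$ and $r_i\to0$. If $y_i\in\ov\Om$ and $(y_i-z_i)/r_i\to y\neq0$, then
$$
r_i^{N+1}\nabla_x\cG(z_i,y_i)\to\nabla_x\cG_n(0,y).
$$
Moreover, $\Lambda$ is continuous and positive.
\end{lemma}
\begin{proof}
The Green function is symmetric, and $0\leq G(x,y)\leq\Phi(x-y)\leq C|x-y|^{2s-N}$, where $\Phi$ is the fundamental solution. Put $R=|x-y|$. We first note that
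$$
G(x,y)\leq C\delta^s(y)R^{s-N}.
$$
This is clear if $\delta(y)\geq cR$. Otherwise it follows from Lemma \ref{lem:known}(ii), applied to $G(x,\cdot)$ in a ball of radius comparable to $R$ centred at the projection of $y$.

Thus $G(\cdot,y)/\delta^s(y)$ is $L$-harmonic in $\Om\setminus\{y\}$ and is bounded by the locally integrable function $C|\cdot-y|^{s-N}$. We apply to it, at a scale comparable to $R$, the interior estimates if $\delta(x)\geq cR$ and Lemma \ref{lem:known}(ii) otherwise. This gives \eqref{eq:G}. By symmetry the same bounds hold for the derivatives in $y$. The same proof works in half-spaces.

Let $G^i(x,y)=r_i^{N-2s}G(z_i+r_ix,z_i+r_iy)$ be the Green function of $D_i=(\Om-z_i)/r_i$. Fix $y$ with $y\cdot n>0$. The functions $\Phi(\cdot-y)-G^i(\cdot,y)$ are uniformly bounded and $L$-harmonic in $D_i$. By the above bounds, any subsequential limit of $G^i(\cdot,y)-G_n(\cdot,y)$ is continuous, is $L$-harmonic in $\{x\cdot n>0\}$, and vanishes outside this set and at infinity. It is therefore zero.

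So $r_i^N\cG(z_i+r_i\,\cdot,z_i+r_i\,\cdot)\to\cG_n$ at interior points. These functions are locally uniformly Lipschitz off the diagonal, so the convergence holds up to the boundary. Interpolation with the bound on $\nabla_x^2$ gives the convergence of the gradients.

The same argument, with half-spaces in place of $D_i$, shows that $\cG_n$ is continuous in $n$. By Lemma \ref{lem:known}(iv), $\cG_n(0,y)>0$ when $y\cdot n>0$. The function $y\mapsto(y\cdot n)_+^s\cG_n(0,y)$ is $L$-harmonic in the half-space, being the limit of $G_n(tn,\cdot)/t^s$ locally uniformly there and in $L^1_s$. A second use of Lemma \ref{lem:known}(iv) gives $\cG_n(0,\omega)>0$ for $0\neq\omega\perp n$.
\end{proof}

\subsection{A lemma on sequences}
The following is a discrete variant of a lemma of Merle and Zaag \cite{MZ}.

\begin{lemma}\label{lem:seq}
Let $\kappa_j,\beta_j,E_j\geq0$ and $\sigma_j=\kappa_j+\beta_j+E_j$ satisfy \eqref{eq:system} for all $j\geq0$. Assume that $0<\sigma_j\leq\eta$ and $\sigma_j\to0$, where $\eta$ is small depending only on the constant in \eqref{eq:system}. Then either $\sigma_j=O(2^{-j})$ or $\kappa_j+E_j=o(\beta_j)$. The second alternative holds if $E_0\leq\eta\beta_0$.
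\end{lemma}
\begin{proof}
Put
$$
\bar\sigma_j=\max_{i\geq0}2^{-|i-j|}\sigma_i,\qquad\omega_j=\sup_{l\geq j}\Big(4^{-l}\frac{E_0}{\sigma_0}+\sum_{i<l}4^{i-l}\sigma_i\Big).
$$
Then $\bar\sigma_i\leq2^{|i-j|}\bar\sigma_j$, and $\omega_j$ decreases to $0$. Iterating \eqref{eq:system}, we get
$$
E_j\leq8^{-j}E_0+C\sum_{i<j}8^{i-j}\sigma_i^2\leq C\omega_j\bar\sigma_j,\qquad\kappa_j\leq C\sum_{i\geq j}8^{j-i}E_i\leq C\omega_j\bar\sigma_j .
$$
Hence
\begin{equation}\label{eq:env}
\kappa_j+E_j+|\sigma_{j+1}-\sigma_j|\leq C_1\omega_j\bar\sigma_j .
\end{equation}
Choose $j_0$ with $C_1\omega_{j_0}\leq1/8$. Let $j\geq j_0$, and suppose that the maximum defining $\bar\sigma_j$ is attained at some $i\geq j_0$, $i\neq j$. Then $\bar\sigma_i=\sigma_i$. By \eqref{eq:env}, the neighbour $i'$ of $i$ in the direction of $j$ satisfies $\sigma_{i'}\geq\frac34\sigma_i$. This contradicts maximality.

Therefore $\bar\sigma_j\leq\max(\sigma_j,2^{j_0-j})$ for $j\geq j_0$. The sequence $2^j\bar\sigma_j$ is nondecreasing. If it is bounded, the first alternative holds. If not, then $\bar\sigma_j=\sigma_j$ for large $j$, and \eqref{eq:env} gives the second one. Finally, if $E_0\leq\eta\beta_0$, then $\omega_0\leq2\eta$. We may then take $j_0=0$, so that $\bar\sigma_j=\sigma_j$ for all $j$.
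\end{proof}

\subsection{Tangential derivatives}
\begin{lemma}\label{lem:comm}
Let $u$ satisfy \eqref{eq:norm} and $z\in\de\Om\cap B_1$. Let $X\in C^\infty_c(B_1;\R^N)$ satisfy $X\cdot\nabla\delta=0$ in $\Om$. Then $L(X\cdot\nabla u)$ is bounded in $\{u>0\}$ near $z$.
\end{lemma}
\begin{proof}
We multiply $u$ by a cut-off function supported in $B_1$ and equal to $1$ near $z$. This changes $L(X\cdot\nabla u)$ and $\nabla Lu$ by bounded functions near $z$. By Theorem \ref{th:1}, we then have $v\in C^{0,1}(\ov\Om)$ and $u\in C^s(\R^N)\cap W^{1,1}(\R^N)$.

Let $x\in\{u>0\}$ be close to $z$. Then $u$ is $C^2$ near $x$ and $|\nabla Lu(x)|\leq C$. An integration by parts gives
\begin{align*}
L(X\cdot\nabla u)(x)-X(x)\cdot\nabla Lu(x)&=p.v.\int(X(x)-X(y))\cdot\nabla u(y)\,K(x-y)\,dy\\
&=p.v.\int(u(x)-u(y))\dv_y\big[(X(x)-X(y))K(x-y)\big]\,dy .
\end{align*}
The boundary term on $\de B_\e(x)$ is $O(\e^{2-2s})$, because its leading part is odd. The last kernel equals $K_x(x-y)+O(\min(|x-y|,1)|x-y|^{-N-2s})$, where
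$$
K_x(y)=-\dv X(x)\,K(y)-(DX(x)y)\cdot\nabla K(y).
$$
The remainder gives a bounded contribution, since $u\in C^s(\R^N)$.

The kernel $K_x$ is even and homogeneous of degree $-N-2s$, and it is uniformly bounded on the sphere. Take coordinates in which the projection of $x$ on $\de\Om$ is the origin and $x=te_N$. The operator with kernel $K_x$ annihilates $(y_N)_+^s$ at $x$. We may therefore replace $u$ by
$$
w=u-v(0)(y_N)_+^s=\delta^s(v-v(0))+v(0)\big(\delta^s-(y_N)_+^s\big).
$$
In $B_\varrho$, $\varrho\leq\bar r$, we have $(y_N-C\varrho^2)_+\leq\delta\leq(y_N+C\varrho^2)_+$. Hence $\int_{B_\varrho}|w|\leq C\varrho^{N+1+s}$. Also $|w(y)|\leq C|y|^s$ in $\R^N$. Finally, by \eqref{eq:v}, $|w|\leq Ct^{1+s}$ and $[\nabla w]_{C^s}\leq C$ in $B_{t/4}(x)$.

So the ball $B_{t/4}(x)$ contributes $O(t^{1-s})$ to $p.v.\int(w(x)-w(y))K_x(x-y)\,dy$. A dyadic annulus around $x$ of radius $\varrho\in[t/4,\bar r/4]$ contributes $O(\varrho^{1-s})$, and the remaining region contributes $O(1)$. The sum is bounded.
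\end{proof}

\end{document}
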